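\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bin}{\{0,1\}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\ACC}{\mathsf{ACC}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\Thr}{\mathsf{Thr}}
\newcommand{\sgn}{\mathsf{sgn}}
\newcommand{\msb}{\mathsf{msb}}
\newcommand{\Eval}{\mathsf{Eval}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}

\title{Pseudorandom Functions in $\mathrm{NC}^1$ from High-Noise LPN and Local PRGs\\
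(Or: Which Generators Give Low-Depth PRFs)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize pseudorandom functions (PRFs) in $\NC^1$ in terms of pseudorandom generators (PRGs). Such PRFs exist if and only if, for every $\epsilon>0$, some PRG multiplies its seed length by a factor $K$ in depth at most $\epsilon\log K$. We also show that one threshold gate removes even very heavy noise from a pseudorandom object. Assuming only polynomial hardness, we obtain $\NC^1$ PRFs:
\begin{itemize}
\item from \textbf{Learning Parity with Noise (LPN) at any noise rate} up to $1/2-1/\poly(n)$, and in particular from classical constant-noise LPN, where Ding, Jain and Komargodski needed rate $n^{-\Omega(1)}$;
\item from \textbf{any PRG in $\NC^0$ with superlinear stretch}, where polynomial stretch even gives PRFs in $\AC^0[2]$;
\item from \textbf{Learning With Errors (LWE) with a constant modulus-to-noise ratio}, and from constant-noise \textbf{sparse LPN} with $n\log^{\omega(1)}n$ equations.
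\end{itemize}
The first ingredient is a way to evaluate a GGM tree in which the input selects the programs to be run before any of them is run. The second is a geometrically weighted sum of independent copies of a noiseless function, in which the copies at each scale supply the noise for the next scale. For LPN, the result is a weak PRF that is a single threshold of parities.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

A pseudorandom function (PRF)~\cite{GGM86} is a keyed function that efficient algorithms cannot tell from a random function by querying it. With gates of bounded fan-in, a PRF needs at least logarithmic depth. Which assumptions allow us to meet this bound, that is, to compute a PRF in $\NC^1$? The answer bears on the cost of cryptography and on the limits of learning algorithms and natural proofs~\cite{Kha93,RR97}.

For a long time, $\NC^1$ PRFs came from assumptions with a great deal of structure~\cite{NR04,BPR12,AR16}. Ding, Jain and Komargodski~\cite{DJK26b} recently found a generic route. They showed that a weak PRF (WPRF) in $\NC^1$ suffices, as does a synthesizer~\cite{NR99}. These are still strong objects, since one small circuit must produce an unbounded polynomial number of noiseless pseudorandom bits. Two basic sources of parallel pseudorandomness are not of this kind.

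\paragraph{PRFs from generators?}
A pseudorandom generator (PRG) has bounded output. Whether a parallel PRG gives a parallel PRF is the question left by the sequential construction of~\cite{GGM86}, and it motivated the introduction of synthesizers. For $\NC^1$ PRFs, it has been open even for the most parallel generators: \emph{local} PRGs of polynomial stretch, in which each output reads a constant number of seed bits~\cite{Gol00,IKOS08,App13}. As explained in~\cite[Section~2]{DJK26b}, the GGM tree over such a generator has depth $\omega(\log\lambda)$ when evaluated in the usual way.

\paragraph{PRFs from noisy learning problems?}
The LPN assumption~\cite{BFKL93} provides unboundedly many pseudorandom samples, but each sample needs fresh secret noise. The low-depth constructions from polynomially hard LPN~\cite{YS16,DJK25,DJK26b} take the noise rate to be $n^{-\Omega(1)}$, so that the noise is cheap to sample and is almost always zero. The classical assumption has constant noise rate. It is weaker, because noise can always be added, and it was not known to give PRFs in $\NC^1$.

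\subsection{Our Contributions}

\paragraph{Overview.}
We obtain $\NC^1$ PRFs from both sources, by way of a characterization. The \emph{stretch} $K$ of a generator is its output length divided by its seed length. We call a PRG or WPRF \emph{$\beta$-noisy} if it is pseudorandom after each output bit is flipped independently with probability $(1-\beta)/2$. Its noiseless output may be trivial to distinguish from random.

\begin{theorem}[Informal; see Theorem~\ref{thm:main}]
The following are equivalent.
\begin{enumerate}
\item There is a PRF in $\NC^1$.
\item There is a $\beta$-noisy WPRF in $\NC^1$ with $\beta\ge1/\poly(n)$.
\item For every $\epsilon>0$, there is a $\beta$-noisy PRG of depth $d$ and stretch $K$ such that\\ $d+\log(1/\beta)+\log\log n\le\epsilon\log K$.
\item For every $\epsilon>0$, there is a PRG of depth $d$ and stretch $K$ such that $d\le\epsilon\log K$.
\end{enumerate}
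\end{theorem}

The stretch in the last item may be a constant, and the wiring of the generator may be arbitrary. A synthesizer in $\NC^1$ immediately gives such generators, so the theorem contains the $\NC^1$ transformation of~\cite{DJK26b}.

\paragraph{Corollaries.}
\begin{enumerate}
\item \textbf{LPN (Section~\ref{sec:lpn}).} Polynomially hard LPN with any noise rate up to $1/2-1/\poly(n)$ implies PRFs in $\NC^1$. The range cannot be extended to rates negligibly close to $1/2$ without making the assumption vacuous. Its upper end is the regime that Brakerski, Lyubashevsky, Vaikuntanathan and Wichs~\cite{BLVW19} base on a worst-case decoding problem. Along the way we get a WPRF computed by threshold circuits of depth two, which is the least possible depth.

\item \textbf{LWE (Section~\ref{sec:lwe}).} A constant modulus-to-noise ratio suffices, in place of the ratio $n^{\Omega(1)}$ used in~\cite{DJK26b}.

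\item \textbf{Local PRGs (Section~\ref{sec:local}).} Every PRG in $\NC^0$ that maps $n$ bits to $\omega(n)$ bits gives a PRF in $\NC^1$. If it has $n^{1+\Omega(1)}$ outputs, we get a PRF in $\AC^0[2]$. We also get $\NC^1$ PRFs from constant-noise sparse LPN with $n\log^{\omega(1)}n$ equations.

\item \textbf{WPRFs of constant depth (Section~\ref{sec:constant}).} A WPRF in $\AC^0[2]$ that resists quasi-polynomial attacks gives a PRF in $\AC^0[2]$. Such a WPRF in $\ACC^0$ gives a PRF in $\TC^0$.
\end{enumerate}

\paragraph{Scope.}
As in~\cite{DJK26b}, our PRFs are secure against polynomial-size adversaries, and circuits may be non-uniform. We do not obtain $\NC^1$ PRFs from an arbitrary PRG or one-way function in $\NC^1$. The characterization shows that this is equivalent to making the ratio $d/\log K$ arbitrarily small.

\subsection{More Related Work}

\paragraph{PRFs from local functions.}
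Applebaum and Raykov~\cite{AR16} build $\TC^0$ PRFs from a strong assumption on Goldreich's function over expanders. Ding, Jain and Komargodski~\cite{DJK26a} build $\NC^1$ PRFs from sparse LPN over expanders computable in low depth. Both need security on graphs with a succinct description, a requirement whose risks are studied in~\cite{OST19}. We make no such requirement. Daniely and Vardi~\cite{DV21} derive hardness of learning from random examples from local PRGs.

\paragraph{PRFs of constant depth.}
Subexponential number-theoretic assumptions give PRFs in $\AC^0[2]$ by scaling down~\cite{Kha93,Vio15}. Ball et al.~\cite{BDE26} propose a candidate in this class for subexponential-time adversaries with a bounded number of queries. Our $\AC^0[2]$ construction from local PRGs has a weaker security goal than theirs, and is proved secure under a generic assumption of polynomial hardness. Qian~\cite{Qia26} studies WPRFs in $\TC^0$ from lattices.

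\paragraph{Sources of our techniques.}
Short seeds are used to save size in~\cite{IKOS08} and depth in~\cite{DJK26b}. Hashing into a small domain is due to Levin~\cite{Lev87}, and functions for several query bounds are combined in~\cite{BH12,DS15}. Our interpreter is a simple depth-universal circuit in the sense of~\cite{CH85}.

Using one layer of samples to provide the errors of the next is the chaining idea of Kim~\cite{Kim20}, adapted to low-noise LPN in~\cite{DJK25}. A noisy PRG is a special case of a \emph{fractional} PRG of Chattopadhyay, Hatami, Hosseini and Lovett~\cite{CHHL19}. Their polarizing walk already removes noise, but it takes more than $\beta^{-2}$ sequential nonlinear steps. To get by with one gate we use geometric weights, as in Kane's generator for Gaussian polynomial threshold functions~\cite{Kan14}. The coordinatewise simulation in our proof resembles the rejection kernels of~\cite{BBH18}.

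\section{Technical Overview}

Let $\lambda$ be the security parameter of the PRF. Suppose a PRG $\Gamma$ maps a $\sigma$-bit seed to about $\lambda$ blocks of $\sigma$ bits, and write $\Gamma_u$ for block $u$. A GGM tree of height $c$ maps $(u_1,\dots,u_c)$ to
\[
\Gamma_{u_c}(\cdots\Gamma_{u_1}(y)\cdots).
\]
If each level computes all blocks and then keeps one, it costs depth $\log\lambda$ however shallow $\Gamma$ is. A superpolynomial domain needs $c=\omega(1)$, so this is too much.

\paragraph{Idea 1: Select the program.}
The circuit for $\Gamma_{u_i}$ depends on $u_i$ but not on the state. We can therefore look up descriptions of all $c$ circuits in parallel, paying $O(\log\lambda)$ once, and then run them on an interpreter. If $\Gamma$ has depth $D$, the interpreter needs depth $O(D+\log\sigma)$. It fetches seed bits by their addresses and evaluates a formula on them. The total is
\[
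O(\log\lambda)+c\cdot O(D+\log\sigma).
\]
So we want both $D$ and $\log\sigma$ to be at most $(\log\lambda)/c$. For constant $c$, polynomial security lets us take $\sigma\le\lambda^{1/c}$. Iterating a generator of depth $\epsilon\log K$ until its stretch reaches $\lambda$ gives $D=O(\epsilon\log\lambda)$.

\paragraph{Idea 2: One tree for each height.}
We now have, for every constant $c$, a function on about $\lambda^c$ points whose whole truth table is pseudorandom. Its depth is $O(\log\lambda)$ with a constant that is \emph{independent of $c$}. We hash the input into each of these domains and XOR the results for $c=1,\dots,\ell(\lambda)$, where $\ell$ grows slowly. A given adversary is defeated by one summand of constant height. Unlike in~\cite{DJK26b}, the state does not have to shrink inside a tree.
\[
\boxed{\text{PRGs with }d/\log K\text{ arbitrarily small}\quad\Longrightarrow\quad\text{PRFs in }\NC^1}
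\]

\paragraph{Idea 3: Let small weights hide large ones.}
Take independent noiseless copies $z_{ij}$ of a noisy generator, arranged in $w$ rows of $k$ copies each. In every output coordinate, we output the sign of
\[
\sum_{i=1}^{w}2^i\sum_{j=1}^{k}(-1)^{z_{ij}}.
\]
Suppose row $i-1$ is truly random. The sum then depends on that row and on $z_{ij}$ only through $B+2z_{ij}$, where $B$ is binomial. For $k\gg\beta^{-2}$, this number says so little about $z_{ij}$ that it can be simulated from a $\beta$-noisy version of $z_{ij}$. Hence $z_{ij}$ can be replaced by a random bit. Once all of row $i$ has been replaced, it hides row $i+1$.

To start the induction, the proof adds a truly random row of weight $1$. This row affects the sign with probability only about $k2^{-w}$, so the construction can leave it out. The hybrid argument is sequential, but the evaluation is a single sum.
\[
\boxed{\text{noisy pseudorandomness}\ +\ \text{one threshold gate}\quad\Longrightarrow\quad\text{pseudorandomness}}
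\]

\section{Preliminaries}

\paragraph{Notation.}
Logarithms are binary, and $[n]=\{1,\dots,n\}$. We write $U_N$ for a uniform $N$-bit string. For $0<\beta\le1$, a \emph{noise bit of bias $\beta$} equals $1$ with probability $(1-\beta)/2$. A string of independent such bits is denoted $E_\beta$. For a real $v$, let $\sgn(v)$ be $1$ if $v<0$ and $0$ otherwise. Conditions on sequences are required only for all sufficiently large indices.

\paragraph{Circuit model.}
Unless stated otherwise, gates compute arbitrary functions of two bits, and we count depth as at least $1$. The classes $\NC^0$ and $\NC^1$ have polynomial size and, respectively, constant and logarithmic depth. The classes $\AC^0[2]$, $\ACC^0$ and $\TC^0$ have polynomial size, constant depth and unbounded fan-in. Besides AND, OR and NOT, they allow parity gates, counting gates for a fixed modulus, and majority gates, respectively. A keyed function is in a class if its evaluation map, which takes both the key and the input, is in the class.

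\paragraph{Indistinguishability.}
Two distributions are \emph{$(t,\delta)$-indistinguishable} if every circuit of size $t$ accepts them with probabilities that differ by at most $\delta$. We write $X_n\approx_c Y_n$ if for every polynomial $t$ this holds with some negligible $\delta$. A reduction may use coins from any distribution that is independent of its challenge, since they can be fixed by averaging.

\begin{definition}[Noisy PRGs]
A \emph{generator} is a sequence $G_n\colon\bin^{\sigma}\to\bin^{K\sigma}$ of polynomial-size circuits, where $\sigma(n)\ge1$ and $K(n)\ge2$ are polynomially bounded integers. We call $K$ its \emph{stretch} and write $d(n)$ for its depth. It is a \emph{$\beta$-noisy PRG} if $G_n(U_\sigma)\oplus E_{\beta(n)}\approx_c U_{K\sigma}$. It is a \emph{PRG} if this holds with $\beta=1$.
\end{definition}

When an output length is not a multiple of the seed length, we discard the surplus bits.

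\begin{definition}[Noisy WPRFs]
A sequence $W_n\colon\bin^{\kappa}\times\bin^{\rho}\to\bin$ of polynomial-size circuits, with $\kappa,\rho\le\poly(n)$, is a \emph{$\beta$-noisy WPRF} if for every polynomial $m$,
\[
\bigl(a_i,\,W_n(s,a_i)\oplus e_i\bigr)_{i\in[m]}\ \approx_c\ (a_i,u_i)_{i\in[m]}.
\]
Here the key $s$, the inputs $a_i$ and the bits $u_i$ are uniform, the $e_i$ are noise bits of bias $\beta(n)$, and all are independent. It is a \emph{WPRF} if this holds with $\beta=1$.
\end{definition}

\begin{definition}[PRFs]
A \emph{PRF} is a sequence of keyed functions $\bin^\lambda\to\bin$, with uniform keys of polynomial length and polynomial-size circuits, that every family of polynomial-size oracle circuits distinguishes from a random function with only negligible advantage.
\end{definition}

Longer outputs are obtained at the same depth by using independent keys.

\subsection{From Pseudorandom Tables to PRFs}

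The next two lemmas are proved by standard arguments in Appendix~\ref{app:omitted}. For $G\colon\bin^\sigma\to\bin^{K\sigma}$, let $G^{[j]}$ be the map that starts from one $\sigma$-bit block and, $j$ times over, replaces every block by its image under $G$.

\begin{lemma}[Trees]\label{lem:tree}
Let $G$ have size $\zeta$ and stretch $K\ge2$, and let $G(U_\sigma)$ be $(t,\delta)$-indistinguishable from uniform. Then $G^{[j]}(U_\sigma)$ is $(t-K^j\zeta,\,K^j\delta)$-indistinguishable from uniform.
\end{lemma}

From now on, $b=\lfloor\log\lambda\rfloor$ and $\Delta=2^b$, so that $\lambda/2<\Delta\le\lambda$.

\begin{lemma}[Combining Tables]\label{lem:combine}
For each integer $c\ge1$, let $T^{(c)}\colon\bin^{cb}\to\bin$ be a sequence of keyed functions, indexed by $\lambda$, whose truth table under a uniform key is $\approx_c U_{\Delta^c}$. Let $\ell(\lambda)\le\log\lambda$ tend to infinity. Suppose that a single polynomial in $\lambda$ bounds the key length and circuit size of $T^{(c)}$ for all $c\le\ell(\lambda)$. Then
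\begin{equation}\label{eq:F}
F(x)=\bigoplus_{c=1}^{\ell(\lambda)}T^{(c)}(A_cx)
\end{equation}
is a PRF. Its key consists of independent keys for the $T^{(c)}$ and independent uniform matrices $A_c\in\F_2^{cb\times\lambda}$.
\end{lemma}

\section{Interpreted GGM: A Generic Construction}\label{sec:generic}

Throughout this section we assume the following.
\begin{equation}\label{eq:hyp}
\text{For every $\epsilon>0$ there is a PRG with $d(n)\le\epsilon\log K(n)$.}
\end{equation}
We first turn these generators into ones with short seeds and about $\lambda$ output blocks.

\begin{lemma}[Stretching]\label{lem:stretch}
For every integer $c\ge1$ there is a PRG $\Gamma^{(c)}\colon\bin^{\sigma}\to\bin^{\Delta\sigma}$, indexed by $\lambda$, with $\sigma\le\lambda^{1/c}$ and depth at most $(\log\lambda)/c$. If there is a PRG in $\NC^0$ with $K(n)\ge n^{\Omega(1)}$, then $\Gamma^{(c)}$ can also be taken in $\NC^0$.
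\end{lemma}

\begin{proof}
Let $G$ satisfy \eqref{eq:hyp} with $\epsilon=1/(2c)$. Fix an integer $a$ such that $G_n$ has at most $n^a$ outputs, and put $n=\lfloor\lambda^{1/(ac)}\rfloor$. The seed length $\sigma$ and the stretch $K$ of $G_n$ are then at most $\lambda^{1/c}$.

Let $j$ be the least integer with $K^j\ge\lambda$, so that $K^j<K\lambda\le\lambda^2$. Let $\Gamma^{(c)}$ output the first $\Delta$ blocks of $G_n^{[j]}$. Its depth is at most
\[
jd\le\epsilon\log K^j\le(\log\lambda)/c.
\]
Since $n$ and $\lambda$ are polynomially related and $K^j\le\lambda^2$, Lemma~\ref{lem:tree} shows that it is a PRG.

For the last claim, let $G$ be the given $\NC^0$ generator. Then $d$ is bounded, and so is $j\le1+\log\lambda/\log K$ for each fixed $c$.
\end{proof}

\begin{lemma}[Interpreter]\label{lem:interpreter}
For all $\sigma,D\ge1$ there is a circuit $\Eval$ of depth $O(D+\log\sigma)$ with the following property. Every map $f\colon\bin^\sigma\to\bin^\sigma$ of depth at most $D$ has a \emph{program} $\pi_f$ such that $\Eval(\pi_f,y)=f(y)$ for all $y$.
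\end{lemma}

\begin{proof}
Unfold each output of $f$ into a complete binary tree of height $D$, padding with projection gates where needed. The program lists an address in $[\sigma]$ for each leaf and a four-bit truth table for each inner node.

The circuit $\Eval$ consists of $\sigma$ trees of this shape. At each leaf, a multiplexer of depth $O(1+\log\sigma)$ reads the addressed bit of $y$. At each inner node, a multiplexer of constant depth uses the values of the two children to pick a bit of the truth table.
\end{proof}

\begin{construction}[PRFs from Shallow Generators]\label{con:generic}
\leavevmode

\noindent\textbf{Parameters.} Choose $\lambda_1<\lambda_2<\cdots$ with $\lambda_c\ge2^c$, such that the bounds on seed length and depth in Lemma~\ref{lem:stretch} hold for $\Gamma^{(c)}$ whenever $\lambda\ge\lambda_c$. For $\lambda\ge\lambda_1$, let $\ell(\lambda)$ be the largest $c$ with $\lambda_c\le\lambda$.

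\smallskip
\noindent\textbf{Building blocks.} Index the output blocks of $\Gamma^{(c)}$ by $u\in\bin^b$, and write $\Gamma^{(c)}_u$ for block $u$. For a seed $y$, define
\[
T^{(c)}_y(u_1,\dots,u_c)=\text{the first bit of }\ \Gamma^{(c)}_{u_c}\bigl(\cdots\Gamma^{(c)}_{u_1}(y)\cdots\bigr).
\]

\noindent\textbf{Function key.} For each $c\le\ell(\lambda)$, a seed for $\Gamma^{(c)}$ and a matrix $A_c\in\F_2^{cb\times\lambda}$.

\smallskip
\noindent\textbf{Evaluation.} On input $x\in\bin^\lambda$, output $F(x)$ as in \eqref{eq:F}.
\end{construction}

\begin{lemma}[Depth]\label{lem:depth}
For all $c\le\ell(\lambda)$, the function $T^{(c)}$ has depth $O(\log\lambda)$, with an absolute implied constant. The same holds for $F$.
\end{lemma}

\begin{proof}
Let $\sigma$ and $D$ be the seed length and depth of $\Gamma^{(c)}$, and let $\pi(u)$ be the program of $\Gamma^{(c)}_u$. Each bit of $\pi(u)$ is a fixed function of $b$ bits, so it has depth $O(b)$. Compute $\pi(u_1),\dots,\pi(u_c)$ in parallel. Then set $y^{(0)}=y$ and $y^{(i)}=\Eval(\pi(u_i),y^{(i-1)})$ for $i\in[c]$. The total depth is
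\[
O(b)+c\cdot O(D+\log\sigma)=O(\log\lambda),
\]
because $D$ and $\log\sigma$ are at most $(\log\lambda)/c$. None of the implied constants depends on $c$. The products $A_cx$ and the final XOR add depth $O(\log\lambda)$.
\end{proof}

\begin{theorem}\label{thm:generic}
Under \eqref{eq:hyp}, Construction~\ref{con:generic} is a PRF in $\NC^1$.
\end{theorem}

\begin{proof}
A circuit with one output and depth $h$ needs at most $2^h$ gates. Lemma~\ref{lem:depth} therefore bounds the sizes of $F$ and of all $T^{(c)}$ with $c\le\ell(\lambda)$ by one polynomial. Each of these $T^{(c)}$ has at most $\lambda$ key bits.

For fixed $c$, the truth table of $T^{(c)}$ consists of the first bits of the blocks of $(\Gamma^{(c)})^{[c]}(y)$. It is pseudorandom by Lemma~\ref{lem:tree}, because $\Delta^c$ is polynomial in $\lambda$. Finally, $\ell(\lambda)\le\log\lambda$ and $\ell(\lambda)\to\infty$, so Lemma~\ref{lem:combine} applies.
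\end{proof}

\section{Removing Noise with One Threshold Gate}\label{sec:noise}

We begin with the statistical fact behind the construction. A bit that is hidden under a wide binomial can be simulated from a very noisy copy of that bit.

\begin{lemma}[Binomial Simulation]\label{lem:binomial}
Let $0<\beta\le1$ and $k\ge8/\beta$, and let $B$ be a sum of $k$ independent uniform bits. There is a randomized map $R\colon\bin\to\{0,\dots,k+2\}$ with the following properties.
\begin{enumerate}
\item If $z$ is a uniform bit independent of $B$, then $R(z)$ is distributed exactly as $B+2z$.
\item If $z$ is a fixed bit and $e$ is a noise bit of bias $\beta$, then $R(z\oplus e)$ is within statistical distance $\exp(-\beta^2k/32)$ of $B+2z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_z$ be the probability mass function of $B+2z$ on $\{0,\dots,m\}$, where $m=k+2$. Define
\[
M=\frac{P_0+P_1}{2},\qquad H=\frac{P_0-P_1}{2},\qquad I=\{v:|H(v)|\le\beta M(v)\}.
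\]
Thus $P_z=M+(-1)^zH$. The reflection $v\mapsto m-v$ exchanges $P_0$ and $P_1$. It therefore preserves $I$ and negates $H$, so $\sum_{v\in I}H(v)=0$. It follows that
\[
Q_y=M+(-1)^y\beta^{-1}H\cdot\mathbf 1_I
\]
is nonnegative and sums to $1$ for each $y\in\bin$. Let $R(y)$ be a sample from $Q_y$. The first claim holds because $(Q_0+Q_1)/2=M$.

For the second claim, note that $\Ex(-1)^{z\oplus e}=(-1)^z\beta$. Hence $R(z\oplus e)$ has mass function $M+(-1)^zH\cdot\mathbf 1_I$, whose distance from $P_z$ is
\[
\frac12\sum_{v\notin I}|H(v)|\le\frac12\sum_{v\notin I}M(v).
\]
To bound this, write $u=m-v$. We have
\[
\binom kv=\binom mv\frac{u(u-1)}{m(m-1)},\qquad\binom k{v-2}=\binom mv\frac{v(v-1)}{m(m-1)}.
\]
Since $u^2+v^2-m\ge m^2/2-m=mk/2$, we get
\[
\frac{|H(v)|}{M(v)}=\frac{|u-v|(m-1)}{u^2+v^2-m}\le\frac{2|m-2v|}{k}.
\]
Suppose that $v=B+2z$ and $|k-2B|\le\beta k/4$. Then $|m-2v|\le\beta k/4+2$, so the ratio is at most $\beta/2+4/k\le\beta$, and $v\in I$. By Hoeffding's inequality,
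\[
\sum_{v\notin I}M(v)\le\Pr\bigl[|k-2B|>\beta k/4\bigr]\le2\exp(-\beta^2k/32).\qedhere
\]
\end{proof}

To treat generators and WPRFs together, we allow a public argument $p$. It is empty for a generator, and it is the list of sample inputs for a WPRF.

\begin{construction}[Noise Removal]\label{con:noise}
Let $Z(p,s)\in\bin^N$ be a function of a public string $p$ and a seed $s$.

\smallskip
\noindent\textbf{Parameters.} A bias $\beta$, an integer $w\ge1$, and the least odd integer $k\ge32w/\beta^2$.

\smallskip
\noindent\textbf{Seed.} A tuple $\mathbf s=(s_{ij})_{i\in[w],j\in[k]}$ of independent uniform seeds for $Z$.

\smallskip
\noindent\textbf{Evaluation.} Let $z_{ij}=Z(p,s_{ij})$. Working separately in each of the $N$ coordinates, output
\[
Z'(p,\mathbf s)=\Thr\bigl((z_{ij})_{i,j}\bigr)\coloneqq\sgn\Bigl(\sum_{i=1}^w2^i\sum_{j=1}^k(-1)^{z_{ij}}\Bigr).
\]
\end{construction}

By iterated addition, $\Thr$ has bounded fan-in circuits of size $\poly(kw)$ and depth $O(\log(kw))$.

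\begin{theorem}[Noise Removal]\label{thm:noise}
Let $Z$ have size $\zeta$, and let $p$ and $s$ be independent and uniform. Suppose that $(p,Z(p,s)\oplus E_\beta)$ and $(p,U_N)$ are $(t,\delta)$-indistinguishable. Then $(p,Z'(p,\mathbf s))$ and $(p,U_N)$ are $(t',\delta')$-indistinguishable, where
\[
t'=t-(\zeta+N)\cdot\poly(kw),\qquad\delta'=kw\,(\delta+2N2^{-w}).
\]
\end{theorem}

\begin{proof}
Add a row of independent uniform strings $z_{01},\dots,z_{0k}\in\bin^N$. Define vectors in $\Z^N$ by
\[
V=\sum_{i=1}^w2^i\sum_{j=1}^k(-1)^{z_{ij}},\qquad V^+=\sum_{i=0}^w2^i\sum_{j=1}^k(-1)^{z_{ij}}.
\]
Order the pairs $(i,j)\in[w]\times[k]$ lexicographically. For $0\le h\le kw$, hybrid $\mathbf H_h$ outputs $(p,V^+)$, where the first $h$ strings $z_{ij}$ are independent and uniform and the others are $Z(p,s_{ij})$.

\paragraph{Step 1: Adjacent hybrids.}
Let $(i,j)$ be the $h$-th pair. Row $i-1$ is uniform in both $\mathbf H_{h-1}$ and $\mathbf H_h$. Let $B=\sum_{j'}z_{i-1,j'}\in\Z^N$. Its coordinates are independent binomials, independent of $p$ and of the other rows. In each coordinate, row $i-1$ and $z_{ij}$ together contribute
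\[
2^{i-1}(k-2B)+2^i(1-2z_{ij})=2^{i-1}(k+2)-2^i(B+2z_{ij})
\]
to $V^+$.

Given a challenge $(p,y)$, the reduction applies the map $R$ of Lemma~\ref{lem:binomial} independently to each bit of $y$, and uses the result in place of $B+2z_{ij}$. It generates all remaining strings as the two hybrids prescribe, with its own seeds and random bits, and outputs $(p,V^+)$.

If $y$ is uniform, the output is exactly $\mathbf H_h$. If $y=Z(p,s)\oplus E_\beta$, then after conditioning on $p$ and $s$ the lemma applies independently in each coordinate. The output is therefore within distance $N\exp(-\beta^2k/32)\le N2^{-w}$ of $\mathbf H_{h-1}$.

The values $R(0)$ and $R(1)$ for each coordinate can be drawn in advance and hardwired, along with all other coins. So the reduction has size $(\zeta+N)\poly(kw)$. Summing over $h$, any test of size $t-(\zeta+N)\poly(kw)$ distinguishes $\mathbf H_0$ from $\mathbf H_{kw}$ with advantage at most
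\[
\eta\coloneqq kw\,(\delta+N2^{-w}).
\]

\paragraph{Step 2: The last hybrid.}
In $\mathbf H_{kw}$, the coordinates of $V^+$ are independent of each other and of $p$. Each is symmetric about zero, and is odd because $k$ is odd. Thus $\sgn(V^+)$ is uniform and independent of $p$.

Call $V^+$ \emph{bad} if some coordinate has absolute value at most $k$. In one coordinate, the contribution $\sum_{i=0}^w2^i(-1)^{z_{i1}}$ of the first column is uniform on $2^{w+1}$ consecutive odd integers. For any fixed values of the other columns, at most $k+1$ of these integers put the total in $[-k,k]$. So in $\mathbf H_{kw}$, the vector $V^+$ is bad with probability at most $N(k+1)2^{-w-1}\le Nk2^{-w}$.

\paragraph{Step 3: Removing the added row.}
Let $\mathcal D$ be a test of size $t'$. Let $\mathcal D^+$ accept $(p,V^+)$ if $V^+$ is bad or if $\mathcal D$ accepts $(p,\sgn(V^+))$. This adds $N\poly(kw)$ gates.

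The vectors $V$ and $V^+$ differ by at most $k$ in each coordinate, so their signs agree unless $V^+$ is bad. In $\mathbf H_0$ we have $\sgn(V)=Z'(p,\mathbf s)$. Therefore
\begin{align*}
\Pr[\mathcal D(p,Z'(p,\mathbf s))=1]&\le\Pr[\mathcal D^+(\mathbf H_0)=1]\\
&\le\Pr[\mathcal D^+(\mathbf H_{kw})=1]+\eta\\
&\le\Pr[\mathcal D(p,U_N)=1]+Nk2^{-w}+\eta.
\end{align*}
The same holds for the negation of $\mathcal D$, and $Nk2^{-w}+\eta\le\delta'$.
\end{proof}

\subsection{The Characterization}

\begin{theorem}[Main Theorem]\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[(1)] There is a PRF in $\NC^1$.
\item[(2)] There is a $\beta$-noisy WPRF in $\NC^1$ for some $\beta(n)\ge1/\poly(n)$.
\item[(3)] For every $\epsilon>0$ there are a function $\beta$ and a $\beta$-noisy PRG with
\[
d(n)+\log(1/\beta(n))+\log\log n\le\epsilon\log K(n).
\]
\item[(4)] For every $\epsilon>0$ there is a PRG with $d(n)\le\epsilon\log K(n)$.
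\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$. Polynomially many random inputs collide with negligible probability, so a PRF is a WPRF. Take $\beta=1$.

\smallskip
$(2)\Rightarrow(3)$. Fix an integer $a$ such that $\kappa+\rho\le n^a$, $1/\beta\le n^a$, and $W_n$ has depth at most $a\log n$. Fix an integer $h\ge(2a+1)/\epsilon$ and put $m=n^{a+h}$. Consider the map
\[
(s_1,\dots,s_m,a_1,\dots,a_m)\longmapsto\bigl(W_n(s_i,a_j)\bigr)_{i,j\in[m]}.
\]
After noise is added, the rows of this table can be replaced by uniform strings one at a time, because a reduction that sees the $a_j$ can compute the other rows itself. So the map is a $\beta$-noisy PRG. Its stretch is $K=\lfloor m/(\kappa+\rho)\rfloor\ge n^h$, and
\[
d+\log(1/\beta)+\log\log n\le(2a+1)\log n\le\epsilon\log K.
\]

$(3)\Rightarrow(4)$. Take a generator as in (3) with $\epsilon\le1/20$. Apply Construction~\ref{con:noise} with empty $p$ and $w=\lceil\log^2n\rceil$. For large $n$,
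\[
\log(kw)\le2\log(1/\beta)+4\log\log n+O(1)\le5\epsilon\log K.
\]
In particular, $kw\le K^{1/4}$ is polynomially bounded. Since $2^{-w}$ is negligible, Theorem~\ref{thm:noise} shows that the new generator is a PRG. Its stretch is $K'=\lfloor K/(kw)\rfloor\ge\sqrt K$ for large $n$. Its depth is $d+O(\log(kw))\le C\epsilon\log K'$ for an absolute constant $C$. As $\epsilon$ can be arbitrarily small, (4) follows.

\smallskip
$(4)\Rightarrow(1)$. This is Theorem~\ref{thm:generic}.
\end{proof}

\begin{remark}
A synthesizer is, by definition, a function for which the tables in the proof of $(2)\Rightarrow(3)$ are pseudorandom without noise. A synthesizer in $\NC^1$ therefore gives (4) directly. This recovers the $\NC^1$ case of the transformation in~\cite{DJK26b}.
\end{remark}

\section{\texorpdfstring{$\NC^1$}{NC1} PRFs from LPN}\label{sec:lpn}

\begin{definition}[LPN Assumption~\cite{BFKL93}]
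Let $0<\mu(n)<1/2$. The assumption $\mathsf{LPN}_\mu$ states that for every polynomial $m$,
\[
(A,\,As\oplus e)\approx_c(A,\,U_m).
\]
Here $A\in\F_2^{m\times n}$ and $s\in\F_2^n$ are uniform, and the bits of $e$ are independently $1$ with probability $\mu$.
\end{definition}

\begin{theorem}[PRFs from LPN]\label{thm:lpn}
Suppose $\mathsf{LPN}_\mu$ holds for some $\mu(n)\le1/2-1/\poly(n)$. Then there is a PRF in $\NC^1$. Moreover, let $\log^2n\le w\le\poly(n)$, and let $k$ be the least odd integer with $k\ge32w/(1-2\mu)^2$. Then
\begin{equation}\label{eq:wprf}
W(\mathbf s,a)=\sgn\Bigl(\sum_{i=1}^w2^i\sum_{j=1}^k(-1)^{\langle s_{ij},a\rangle}\Bigr),\qquad s_{ij},a\in\F_2^n,
\end{equation}
is a WPRF.
\end{theorem}

\begin{proof}
The assumption says that the inner product modulo $2$ is a $\beta$-noisy WPRF with $\beta=1-2\mu\ge1/\poly(n)$. This function is in $\NC^1$, so Theorem~\ref{thm:main} gives the PRF. For \eqref{eq:wprf}, apply Theorem~\ref{thm:noise} with $p=A$, $Z(A,s)=As$ and $N=m$. The parameters $k$ and $w$ do not depend on $m$.
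\end{proof}

\begin{remark}
For each key, \eqref{eq:wprf} is a threshold circuit of depth two with integer weights, because
\[
(-1)^{\langle s,a\rangle}=1+2\sum_{h=1}^n(-1)^h\,\mathbf 1\Bigl[\textstyle\sum_i s_ia_i\ge h\Bigr].
\]
Depth one is impossible, since linear programming distinguishes a halfspace from a random function. With $w=n$, the bounds in Theorem~\ref{thm:noise} also carry subexponential hardness of LPN over to the WPRF. Since \eqref{eq:wprf} is explicit, it can be fed into the transformation of~\cite{DJK26b} when a uniformly constructible PRF is wanted.
\end{remark}

\section{\texorpdfstring{$\NC^1$}{NC1} PRFs from LWE}\label{sec:lwe}

As in~\cite{DJK26b}, we let the modulus $q(n)\ge2$ be a polynomially bounded power of two.

\begin{definition}[LWE Assumption~\cite{Reg09}]
Let $\chi=\chi(n)$ be a distribution on $\Z_q$. The assumption $\mathsf{LWE}_{q,\chi}$ states that for every polynomial $m$, we have $(A,As+e)\approx_c(A,u)$. Here $A\in\Z_q^{m\times n}$, $s\in\Z_q^n$ and $u\in\Z_q^m$ are uniform, and $e\sim\chi^m$.
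\end{definition}

Let $\omega=\exp(2\pi\mathrm i/q)$ and $\widehat\chi=\Ex_{e\sim\chi}\,\omega^e$. The only property of the error that we need is that this one Fourier coefficient is noticeable.

\begin{theorem}[PRFs from LWE]\label{thm:lwe}
If $\mathsf{LWE}_{q,\chi}$ holds and $|\widehat\chi|\ge1/\poly(n)$, then there is a PRF in $\NC^1$.
\end{theorem}

\begin{proof}
Let $\msb(z)$ be the top bit of $z\in\{0,\dots,q-1\}$. The function $W(s,a)=\msb(\langle a,s\rangle\bmod q)$ is in $\NC^1$. By Theorem~\ref{thm:main}, it suffices to show that it is a noisy WPRF with inverse-polynomial bias.

The function $f(z)=(-1)^{\msb(z)}$ satisfies $f(z+q/2)=-f(z)$. Its Fourier expansion therefore has the form $f(z)=\sum_{h\text{ odd}}\gamma_h\omega^{hz}$. Put $L=\sum_h|\gamma_h|$. By Parseval and Cauchy--Schwarz, $1\le L\le\sqrt q$.

Transform each sample $(a,v)$ independently as follows. Choose an odd $h$ with probability $|\gamma_h|/L$. Output $a'=h^{-1}a$, together with a bit $y$ drawn so that
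\[
\Ex(-1)^y=\operatorname{Re}\Bigl(\frac{\gamma_h}{|\gamma_h|}\cdot\frac{|\widehat\chi|}{\widehat\chi}\cdot\omega^v\Bigr).
\]
The coins for one sample are $h$ and a table of $q$ bits, so the reduction has polynomial size. The vector $a'$ is uniform, and independent of $h$, $s$ and the error.

If $v$ is uniform, then $y$ is uniform and independent of $a'$. Otherwise $v=h\langle a',s\rangle+e$, and averaging over $h$ and $e$ gives
\[
\Ex\bigl[(-1)^y\mid a',s\bigr]=\frac{|\widehat\chi|}{L}\operatorname{Re}\sum_h\gamma_h\omega^{h\langle a',s\rangle}=\frac{|\widehat\chi|}{L}\,f(\langle a',s\rangle).
\]
Hence $y$ is $W(s,a')$ XORed with an independent noise bit of bias $|\widehat\chi|/L\ge1/\poly(n)$.
\end{proof}

\begin{corollary}
Let $\alpha>0$ be any constant and let $q(n)\to\infty$. Let $\chi$ be a Gaussian of standard deviation $\alpha q$, rounded to the nearest integer and reduced modulo $q$. Then $\mathsf{LWE}_{q,\chi}$ implies a PRF in $\NC^1$.
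\end{corollary}

\begin{proof}
For the unrounded Gaussian $X$, we have $\Ex\exp(2\pi\mathrm iX/q)=\exp(-2\pi^2\alpha^2)$. Rounding changes this by at most $\pi/q$, so $|\widehat\chi|=\Omega(1)$.
\end{proof}

\section{\texorpdfstring{$\NC^1$ and $\AC^0[2]$}{NC1 and AC0[2]} PRFs from Local PRGs}\label{sec:local}

\begin{corollary}[Superlinear Stretch]
If there is a PRG in $\NC^0$ that maps $n$ bits to $\omega(n)$ bits, then there is a PRF in $\NC^1$. The same holds if PRGs of one fixed locality achieve every constant stretch.
\end{corollary}

\begin{proof}
In both cases $d$ is bounded and $K$ can be made arbitrarily large. This gives item (4) of Theorem~\ref{thm:main}.
\end{proof}

The next assumption is a form of Alekhnovich's sparse LPN assumption~\cite{Ale03}.

\begin{corollary}[Sparse LPN]
Fix constants $r\ge3$ and $\beta>0$. Suppose that for every constant $C$ there are matrices $A_n$ over $\F_2$, with $n$ columns, $n\lceil\log^Cn\rceil$ rows and at most $r$ ones per row, such that $A_nU_n\oplus E_\beta$ is computationally indistinguishable from uniform. Then there is a PRF in $\NC^1$.
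\end{corollary}

\begin{proof}
The map $s\mapsto A_ns$ is a $\beta$-noisy PRG with $d+\log(1/\beta)=O(1)$ and $\log K\ge C\log\log n$. Taking $C=2/\epsilon$ gives item (3) of Theorem~\ref{thm:main}.
\end{proof}

When the stretch is polynomial, an output of the tree depends on a constant number of seed bits. The seeds are also so short that we can try all possible sequences of addresses in parallel.

\begin{theorem}[Polynomial Stretch]\label{thm:ac}
If there is a PRG in $\NC^0$ that maps $n$ bits to $n^{1+\Omega(1)}$ bits, then there is a PRF in $\AC^0[2]$. For each key, it is computed by a polynomial-size $\mathrm{OR}\circ\mathrm{AND}\circ\mathrm{OR}\circ\mathrm{AND}$ circuit whose inputs are parities of input bits and their negations.
\end{theorem}

\begin{proof}
Use Construction~\ref{con:generic} with the $\NC^0$ generators of Lemma~\ref{lem:stretch}. We may increase the thresholds $\lambda_c$ freely, and security follows from Theorem~\ref{thm:generic}. It remains to describe the circuit.

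Fix $c$, and let $r\ge1$ bound the locality of $\Gamma^{(c)}$. For each block index $u$ and position $p\in[\sigma]$, write
\[
\Gamma^{(c)}_u(y)_p=P_{u,p}\bigl(y_{g(u,p,1)},\dots,y_{g(u,p,r)}\bigr),
\]
where $P_{u,p}$ is a predicate and $g$ gives addresses in $[\sigma]$.

Unfold $T^{(c)}_y(u_1,\dots,u_c)$ into an $r$-ary tree of height $c$. The root has address $1$. If a node at depth $h<c$ has address $p$, its $j$-th child has address $g(u_{c-h},p,j)$, and we label the node with the truth table of $P_{u_{c-h},p}$. We label a leaf of address $p$ with $y_p$. The output of $T^{(c)}$ is a fixed function of these labels. Their total length $L_c$ depends on $c$ but not on $\lambda$.

Consider one bit of the label of the node reached by the path $(j_1,\dots,j_h)$. Let $\Lambda(p)$ be the value this bit would have if the node had address $p$. For fixed $p$, this is a function of the block $u_{c-h}$ when $h<c$, and it is a key bit when $h=c$. With $p_0=1$, the label bit equals
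\[
\bigwedge_{(p_1,\dots,p_h)\in[\sigma]^h}\Bigl(\Lambda(p_h)\ \vee\ \bigvee_{i=1}^h\bigl[g(u_{c-i+1},p_{i-1},j_i)\ne p_i\bigr]\Bigr).
\]
Indeed, the true sequence of addresses is the only one that makes all the inequalities false. Negating $\Lambda$ gives the negation of the label bit.

The outer AND has at most $\sigma^c\le\lambda$ inputs. Each inner condition is a key literal or a function of a single $b$-bit block, so it has a DNF with at most $\lambda$ terms. Thus each label bit and its negation have $\mathrm{AND}\circ\mathrm{OR}\circ\mathrm{AND}$ circuits with $O(c\lambda^2)$ gates.

Now choose the thresholds so that $L_1+\dots+L_c\le\log\lambda_c$. Then $F$ is a function of at most $\log\lambda$ label bits, and so is a DNF in them with at most $\lambda$ terms. Substitute the circuits above and merge the two adjacent AND layers. This gives a polynomial-size $\mathrm{OR}\circ\mathrm{AND}\circ\mathrm{OR}\circ\mathrm{AND}$ circuit in the literals of the seeds and of the strings $A_cx$. Each bit of $A_cx$ is a parity of products of one key bit and one input bit. This proves both claims.
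\end{proof}

\section{Constant-Depth PRFs from WPRFs}\label{sec:constant}

Lemma~\ref{lem:combine} also gives a constant-depth analogue of the weak-to-strong transformation of~\cite{DJK26b}, under a stronger security assumption. Call a WPRF \emph{quasi-polynomially secure} if, for every constant $C$, circuits of size $2^{\log^Cn}$ that see up to $2^{\log^Cn}$ samples have advantage at most $2^{-\log^Cn}$. We use two known depth reductions.

\begin{lemma}[\cite{AH94,BT94}]\label{lem:flatten}
There is an absolute constant $h_0$ with the following property. Every family of Boolean functions with $\AC^0[2]$ circuits of size $\poly(n)$ has circuits over the same gates of depth $h_0$ and size $2^{(\log n)^{O(1)}}$. Every family with $\ACC^0$ circuits of size $\poly(n)$ has circuits of AND, OR, NOT and majority gates of depth $h_0$ and size $2^{(\log n)^{O(1)}}$.
\end{lemma}

\begin{theorem}
A quasi-polynomially secure WPRF in $\AC^0[2]$ implies a PRF in $\AC^0[2]$. A quasi-polynomially secure WPRF in $\ACC^0$ implies a PRF in $\TC^0$.
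\end{theorem}

\begin{proof}
Let $W_n$ have $\kappa$-bit keys. For a tuple $\mathbf a$ of $\kappa$ inputs, write $W_n(y,\mathbf a)\in\bin^\kappa$ for the tuple of outputs. Fix $c$. Let $\Phi_c(y,\mathbf a_1,\dots,\mathbf a_c)$ be the first bit of $y^{(c)}$, where $y^{(0)}=y$ and $y^{(i)}=W_n(y^{(i-1)},\mathbf a_i)$.

The function $\Phi_c$ lies in the same class as $W$. By Lemma~\ref{lem:flatten}, for some $e=e(c)\ge2$ it has circuits of depth $h_0$ and size $2^{\log^en}$ over the gates of the target class. Set $n=\lfloor2^{(\log\lambda)^{1/e}}\rfloor$, so that this size is at most $\lambda$.

Following~\cite{DJK26b}, we store random inputs in the key. The key of $T^{(c)}$ consists of $y$ and independent uniform tuples $\mathbf a_{i,u}$ for $i\in[c]$ and $u\in\bin^b$. Define
\[
T^{(c)}(u_1,\dots,u_c)=\Phi_c(y,\mathbf a_{1,u_1},\dots,\mathbf a_{c,u_c}).
\]
Selecting the tuples takes two layers of AND and OR gates, and $n=\lambda^{o(1)}$. Hence there is a threshold $\lambda_c\ge2^c$ beyond which $T^{(c)}$ has key length and size at most $\lambda^2$. Its depth is independent of $c$.

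To see that the truth table is pseudorandom, use the hybrids of Lemma~\ref{lem:tree}. For the step at a node of depth $i-1$, take a WPRF challenge with $\Delta\kappa$ samples. Its inputs serve as the tuples $\mathbf a_{i,u}$, and its outputs serve as the labels of the children of that node. The reduction can compute everything else. There are at most $\Delta^c$ steps, each with a reduction of size $\poly(\lambda)$. Every polynomial in $\lambda$ is eventually below $2^{\log^{e+1}n}$, so the total advantage is negligible in $\lambda$.

Take the $\lambda_c$ increasing, define $\ell$ as in Construction~\ref{con:generic}, and apply Lemma~\ref{lem:combine}. The hashing and the final XOR have constant depth in both target classes.
\end{proof}

The theorem applies, under their conjectured security, to the WPRF candidates in $\AC^0[2]$ of~\cite{BCG20,BCG21} and to the candidate in $\ACC^0$ of~\cite{BIP18}.

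\appendix
\section{Omitted Proofs}\label{app:omitted}

\subsection{Proof of Lemma~\ref{lem:tree}}

The computation of $G^{[j]}$ is a $K$-ary tree with fewer than $K^j$ inner nodes. List them in breadth-first order. In hybrid $h$, the root and the children of the first $h$ inner nodes receive independent uniform labels. All other labels are computed with $G$, and the labels of the leaves are output. The first hybrid is $G^{[j]}(U_\sigma)$ and the last is uniform.

In hybrid $h-1$, the label of the $h$-th inner node is uniform, and it is used only to compute the labels of its children. So a challenge for $G$ can be placed on those children. This produces hybrid $h-1$ if the challenge is $G(U_\sigma)$, and hybrid $h$ if it is uniform. The reduction evaluates $G$ at most $K^j$ times. Summing over $h$ proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:combine}}

Fix a polynomial $t$ and a constant $c$. Let $\lambda$ be large enough that $\ell(\lambda)\ge c$, and consider an adversary of size $t(\lambda)$. It makes at most $t(\lambda)$ queries.

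First replace $T^{(c)}$ in \eqref{eq:F} by a random function $\mathcal R\colon\bin^{cb}\to\bin$. Given a table of length $\Delta^c$, a polynomial-size reduction can choose the rest of the key and answer all queries. So the replacement changes the acceptance probability by at most a negligible function $\nu_{c,t}(\lambda)$.

Now fix the other summands. Couple the resulting experiment with the ideal one, in which each new query receives a fresh uniform bit and $A_c$ is sampled but never used. The two experiments agree until the adversary has asked two distinct queries $x,x'$ with $A_cx=A_cx'$. In the ideal experiment the queries are independent of $A_c$, so each pair collides with probability $\Delta^{-c}$. The advantage against $F$ is therefore at most
\[
\nu_{c,t}(\lambda)+t(\lambda)^2(2/\lambda)^c.
\]
For every constant $c$, this bound holds for all large $\lambda$. Hence the advantage is eventually below every inverse polynomial. \qed

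\begin{thebibliography}{BLVW19}
\small

\bibitem[AH94]{AH94} E.~Allender and U.~Hertrampf. Depth reduction for circuits of unbounded fan-in. \emph{Information and Computation}, 1994.

\bibitem[Ale03]{Ale03} M.~Alekhnovich. More on average case vs approximation complexity. \emph{FOCS}, 2003.

\bibitem[App13]{App13} B.~Applebaum. Pseudorandom generators with long stretch and low locality from random local one-way functions. \emph{SIAM J. Computing}, 2013.

\bibitem[AR16]{AR16} B.~Applebaum and P.~Raykov. Fast pseudorandom functions based on expander graphs. \emph{TCC}, 2016.

\bibitem[BBH18]{BBH18} M.~Brennan, G.~Bresler, and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018.

\bibitem[BCG+20]{BCG20} E.~Boyle, G.~Couteau, N.~Gilboa, Y.~Ishai, L.~Kohl, and P.~Scholl. Correlated pseudorandom functions from variable-density LPN. \emph{FOCS}, 2020.

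\bibitem[BCG+21]{BCG21} E.~Boyle, G.~Couteau, N.~Gilboa, Y.~Ishai, L.~Kohl, and P.~Scholl. Low-complexity weak pseudorandom functions in AC0[MOD2]. \emph{CRYPTO}, 2021.

\bibitem[BDE+26]{BDE26} M.~Ball, C.~Ducros, S.~Erabelli, L.~Kohl, N.~Resch, and P.~Scholl. Strong pseudorandom functions in $\AC^0[2]$ in the bounded-query setting. \emph{TCC}, 2026. ePrint 2025/2085.

\bibitem[BFKL93]{BFKL93} A.~Blum, M.~Furst, M.~Kearns, and R.~Lipton. Cryptographic primitives based on hard learning problems. \emph{CRYPTO}, 1993.

\bibitem[BH12]{BH12} I.~Berman and I.~Haitner. From non-adaptive to adaptive pseudorandom functions. \emph{TCC}, 2012.

\bibitem[BIP+18]{BIP18} D.~Boneh, Y.~Ishai, A.~Passel\`egue, A.~Sahai, and D.~Wu. Exploring crypto dark matter: New simple PRF candidates and their applications. \emph{TCC}, 2018.

\bibitem[BLVW19]{BLVW19} Z.~Brakerski, V.~Lyubashevsky, V.~Vaikuntanathan, and D.~Wichs. Worst-case hardness for LPN and cryptographic hashing via code smoothing. \emph{EUROCRYPT}, 2019.

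\bibitem[BPR12]{BPR12} A.~Banerjee, C.~Peikert, and A.~Rosen. Pseudorandom functions and lattices. \emph{EUROCRYPT}, 2012.

\bibitem[BT94]{BT94} R.~Beigel and J.~Tarui. On ACC. \emph{Computational Complexity}, 1994.

\bibitem[CH85]{CH85} S.~Cook and H.~J.~Hoover. A depth-universal circuit. \emph{SIAM J. Computing}, 1985.

\bibitem[CHHL19]{CHHL19} E.~Chattopadhyay, P.~Hatami, K.~Hosseini, and S.~Lovett. Pseudorandom generators from polarizing random walks. \emph{Theory of Computing}, 2019.

\bibitem[DJK25]{DJK25} Y.~Ding, A.~Jain, and I.~Komargodski. A new approach for LPN-based pseudorandom functions: Low-depth and key-homomorphic. \emph{STOC}, 2025.

\bibitem[DJK26a]{DJK26a} Y.~Ding, A.~Jain, and I.~Komargodski. Logarithmic-depth pseudorandom functions from well-founded code-based assumptions. ePrint 2026/261.

\bibitem[DJK26b]{DJK26b} Y.~Ding, A.~Jain, and I.~Komargodski. Pseudorandom functions in $\NC^1$ from LWE/LPN/CDH. arXiv:2608.25213, 2026.

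\bibitem[DS15]{DS15} N.~D\"ottling and D.~Schr\"oder. Efficient pseudorandom functions via on-the-fly adaptation. \emph{CRYPTO}, 2015.

\bibitem[DV21]{DV21} A.~Daniely and G.~Vardi. From local pseudorandom generators to hardness of learning. \emph{COLT}, 2021.

\bibitem[GGM86]{GGM86} O.~Goldreich, S.~Goldwasser, and S.~Micali. How to construct random functions. \emph{J. ACM}, 1986.

\bibitem[Gol00]{Gol00} O.~Goldreich. Candidate one-way functions based on expander graphs. ECCC TR00-090, 2000.

\bibitem[IKOS08]{IKOS08} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky, and A.~Sahai. Cryptography with constant computational overhead. \emph{STOC}, 2008.

\bibitem[Kan14]{Kan14} D.~Kane. A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length. \emph{CCC}, 2014. arXiv:1210.1280.

\bibitem[Kha93]{Kha93} M.~Kharitonov. Cryptographic hardness of distribution-specific learning. \emph{STOC}, 1993.

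\bibitem[Kim20]{Kim20} S.~Kim. Key-homomorphic pseudorandom functions from LWE with small modulus. \emph{EUROCRYPT}, 2020.

\bibitem[Lev87]{Lev87} L.~Levin. One-way functions and pseudorandom generators. \emph{Combinatorica}, 1987.

\bibitem[NR99]{NR99} M.~Naor and O.~Reingold. Synthesizers and their application to the parallel construction of pseudo-random functions. \emph{JCSS}, 1999.

\bibitem[NR04]{NR04} M.~Naor and O.~Reingold. Number-theoretic constructions of efficient pseudo-random functions. \emph{J. ACM}, 2004.

\bibitem[OST19]{OST19} I.~Oliveira, R.~Santhanam, and R.~Tell. Expander-based cryptography meets natural proofs. \emph{ITCS}, 2019.

\bibitem[Qia26]{Qia26} C.~Qian. Information loss is all you need: $\TC^0$ pseudorandomness from worst-case lattices. arXiv:2611.05136, 2026.

\bibitem[Reg09]{Reg09} O.~Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM}, 2009.

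\bibitem[RR97]{RR97} A.~Razborov and S.~Rudich. Natural proofs. \emph{JCSS}, 1997.

\bibitem[Vio15]{Vio15} E.~Viola. The communication complexity of addition. \emph{Combinatorica}, 2015.

\bibitem[YS16]{YS16} Y.~Yu and J.~Steinberger. Pseudorandom functions in almost constant depth from low-noise LPN. \emph{EUROCRYPT}, 2016.

\end{thebibliography}
\end{document}
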